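\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\title{The nuclear dimension of crossed products by virtually polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that every action of a virtually polycyclic group on a finite-dimensional, second countable, locally compact Hausdorff space has a crossed product of finite nuclear dimension. The action need not be free.
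\end{abstract}

\maketitle

\section{Introduction}
An action of a countable group $G$ on a locally compact Hausdorff space $X$ gives rise to a $C^*$-algebra, the \emph{crossed product} $C_0(X)\rtimes G$. Crossed products supply many of the basic examples of operator algebras, and much effort has gone into deciding which of them are well behaved. A standard measure of good behaviour is the \emph{nuclear dimension} of Winter and Zacharias \cite{WZ}. This is a noncommutative covering dimension, and its finiteness is the regularity hypothesis in the classification of simple nuclear $C^*$-algebras.

We abbreviate `completely positive and contractive' to c.p.c. A c.p.c.\ map has \emph{order zero} if it sends orthogonal positive elements to orthogonal elements. A \emph{$k$-coloured factorisation} of a $C^*$-algebra $B$ consists of a finite-dimensional $C^*$-algebra $F=F_1\oplus\cdots\oplus F_k$, a c.p.c.\ map $\psi:B\to F$, and a linear map $\theta:F\to B$ that is c.p.c.\ of order zero on each $F_i$.

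\begin{definition}[nuclear dimension]
The \emph{nuclear dimension} $\dimnuc B$ is the least $k$ such that for every finite $\cF\subset B$ and every $\eps>0$ some $(k+1)$-coloured factorisation satisfies $\|\theta\psi(b)-b\|<\eps$ for all $b\in\cF$.
\end{definition}

Suppose that $X$ is compact and metrisable and has finite covering dimension. The crossed product is known to have finite nuclear dimension for minimal actions of $\Z$ \cite{TW}, for free actions of $\Z^m$ \cite{Sza}, and for free actions of finitely generated nilpotent groups \cite{SWZ}. Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST} went beyond polynomial growth. Together with \cite{GWY}, their work covers free actions of virtually polycyclic groups on zero-dimensional spaces, and they also treat free minimal actions of these groups on finite-dimensional spaces.

Actions that are not free are harder, since the stabilisers vary discontinuously. Hirshberg and Wu proved finiteness for all actions of $\Z$ \cite{HW1}, and then for all actions of finitely generated virtually nilpotent groups \cite{HW2}, by an argument that relies on polynomial growth. Using this, Eckhardt and Wu \cite{EW} showed that the group $C^*$-algebra of a virtually polycyclic group has finite nuclear dimension, which is the case in which $X$ is a point. To the best of our knowledge, the question for arbitrary actions of virtually polycyclic groups has remained open. In this note we answer it.

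\begin{theorem}\label{thm:main}
Let $G$ be a virtually polycyclic group. There is a constant $C(G)$ such that for every action of $G$ on a non-empty, second countable, locally compact Hausdorff space $X$ we have
\[
\dimnuc\big(C_0(X)\rtimes G\big)\le C(G)(\dim X+1)^2.
\]
\end{theorem}

We deduce this from a version with coefficients, whose notation is recalled in \cref{sec:background}.

\begin{theorem}\label{thm:relative}
Let $G$ be a virtually polycyclic group. There is a constant $c(G)$ with the following property. Let $A$ be a separable unital $C^*$-algebra with a twisted action of $G$, let $C(X)$ be an invariant unital central subalgebra of $A$, and set
\begin{equation}\label{eq:N}
N=\sup\{\dimnuc(A_x\rtimes H):x\in X,\ H\le G_x\}.
\end{equation}
Then $\dimnuc(A\rtimes G)+1\le c(G)(\dim X+1)^2(N+1)$.
\end{theorem}

Eckhardt and Wu conjecture a link between finite Hirsch length and finite nuclear dimension of group $C^*$-algebras. \cref{thm:relative} gives the following evidence for this.

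\begin{corollary}\label{cor:groups}
Let $\Gamma$ be a countable group with an abelian normal subgroup $\Lambda$ such that $\dim_\Q(\Lambda\otimes\Q)<\infty$ and $\Gamma/\Lambda$ is virtually polycyclic. Then $\dimnuc C^*(\Gamma)<\infty$.
\end{corollary}

The starting point of the proof is an idea from the work of Delabie and Tointon on box spaces \cite[Proposition 4.1]{DT}. They cover all finite quotients of a virtually nilpotent group at once by letting the scale depend on the quotient: by the pigeonhole principle, each quotient has a scale in a fixed range at which the volume of balls grows by only a bounded factor. Polycyclic groups need not have such scales, so we apply the principle to a different quantity. This is essentially the Hirsch length of the subgroup generated by the short elements of a stabiliser. At a scale where it does not grow, the action is locally modelled on a free action of a subquotient of $G$, and the results of \cite{CJMST} can be brought to bear. The passage from a stabiliser to its normaliser goes back, in the Borel setting, to Schneider and Seward \cite{SS}.

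\cref{sec:background} contains preliminary material. In \cref{sec:arb} we bound the nuclear dimension of a crossed product in terms of the number of families of towers needed to exhaust the space. In \cref{sec:poly} we construct these towers for virtually polycyclic groups and deduce the results above.

\section{Background}\label{sec:background}
Throughout, $G$ is an amenable group with a fixed finite symmetric generating set. We write $|g|$ for word length, $B(r)=\{g:|g|\le r\}$, and $G_x$ for the stabiliser of a point $x$.

\bigskip
\noindent\textsc{Nuclear dimension.} Nuclear dimension does not increase on passing to ideals, is unchanged on passing to matrix algebras, and is given by the maximum on finite direct sums. Algebras of finite nuclear dimension are nuclear. All of this can be found in \cite{WZ}.

Order zero c.p.c.\ maps with finite-dimensional domain lift along quotient maps \cite[Proposition 1.2.4]{Win}. Applied to $\ell^\infty(B)\to\ell^\infty(B)/c_0(B)$, this gives the following.

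\begin{lemma}\label{lem:stable}
Let $F$ be finite dimensional, and let $\theta_k:F\to B$ be c.p.c.\ maps such that $\theta_k(a)\theta_k(b)\to0$ whenever $a,b\ge0$ and $ab=0$. Then there are c.p.c.\ order zero maps $\theta_k':F\to B$ with $\|\theta_k-\theta_k'\|\to0$.
\end{lemma}

If $C(Z)$ is a unital central subalgebra of $B$ and $Y\subset Z$ is closed, we write $B_Y$ for the quotient of $B$ by the ideal generated by $C_0(Z\setminus Y)$. We write $B_z$ for $B_{\{z\}}$. For separable $B$ we have
\begin{equation}\label{eq:bundle}
\dimnuc B+1\le(\dim Z+1)\sup_{z\in Z}(\dimnuc B_z+1);
\end{equation}
see \cite[Lemma 3.1]{Car} and \cite[\S3]{HW1}.

\bigskip
\noindent\textsc{Crossed products.} Let $A$ be a separable unital $C^*$-algebra with a twisted action $(\alpha,\sigma)$ of $G$ \cite{PR}. The crossed product $A\rtimes G$ is generated by $A$ and unitaries $u_g$ satisfying $u_gau_g^*=\alpha_g(a)$ and $u_gu_h=\sigma(g,h)u_{gh}$, where $\sigma(g,h)$ is a unitary of $A$. For $H\le G$ there is a conditional expectation $\mathbb E_H:A\rtimes G\to A\rtimes H$ that vanishes on $Au_g$ for $g\notin H$.

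If $C(X)$ is an invariant unital central subalgebra of $A$ then $X$ is compact and metrisable, and $\alpha$ induces a genuine action of $G$ on $X$. We write $g\cdot f=\alpha_g(f)$ for $f\in C(X)$. If $Y\subset X$ is closed and $H$-invariant then $A_Y\rtimes H$ is the quotient of $A\rtimes H$ by the closed span of $C_0(X\setminus Y)(A\rtimes H)$.

\begin{lemma}\label{lem:base}
Suppose that $H\le G$ preserves a closed set $Y\subset X$ and acts on it through a finite quotient. Then $\dimnuc(A_Y\rtimes H)+1\le(\dim X+1)(N+1)$, with $N$ as in \eqref{eq:N}.
\end{lemma}
\begin{proof}
The algebra $C(Y/H)$ is central in $A_Y\rtimes H$. We have $\dim Y/H=\dim Y$, since the quotient map is open with finite fibres \cite{Eng}. In the fibre over an orbit $Hx$, the indicator functions of the points of $Hx$ are equivalent projections summing to $1$, and the corner at $x$ is $A_x\rtimes H_x$. The fibre is therefore a matrix algebra over $A_x\rtimes H_x$, and \eqref{eq:bundle} applies.
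\end{proof}

\noindent\textsc{Covering dimension.} Let a group $W$ act on a compact metrisable space $Q$ with $\dim Q\le d$. Given a finite symmetric set $E\subset W$, call $C\subset Q$ \emph{$E$-independent} if $C\cap eC=\varnothing$ for all $e\in E\setminus\{1\}$. Every compact $E$-independent set has an open $E$-independent neighbourhood. The next two lemmas are of a standard type; compare \cite{Lin,Sza}.

\begin{lemma}\label{lem:colour}
Let $D\subset Q$ be compact, and suppose that no non-trivial element of $E$ fixes a point of $D$. Then $D$ is a union of $|E|(d+1)+1$ compact $E$-independent sets.
\end{lemma}
\begin{proof}
Since $D$ is a finite union of compact $E$-independent sets, it suffices to show that if the conclusion holds for a compact set $D'$ then it holds for $D'\cup P$, where $P$ is compact and $E$-independent.

Enlarge the sets covering $D'$ to open $E$-independent sets. As $\dim D'\le d$, this cover of $D'$ has a closed shrinking $(C_i)$ in which each point lies in at most $d+1$ sets. A point of $P$ then lies in $eC_i$ for at most $|E|(d+1)$ pairs $(e,i)$, so the relatively open sets $P\setminus\bigcup_{e\in E\setminus\{1\}}eC_i$ cover $P$. If $(P_i)$ is a closed shrinking of this cover then the sets $C_i\cup P_i$ are as required.
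\end{proof}

\begin{lemma}\label{lem:position}
Let $P\subset W$ be finite, and for $l=1,\ldots,L$ let $C_l\subset O_l\subset Q$ with $C_l$ compact and $O_l$ open. Then there are open sets $V_l$ with $C_l\subset V_l\subset\overline{V_l}\subset O_l$ such that for every $y\in Q$ the set $Py$ meets $\partial V_l$ for at most $d$ values of $l$.
\end{lemma}
\begin{proof}
We use three facts from dimension theory \cite[Chapter 1]{Eng}. A non-empty closed set $Z\subset Q$ contains a zero-dimensional $F_\sigma$ set whose complement in $Z$ has dimension less than $\dim Z$. A finite union of zero-dimensional $F_\sigma$ sets is zero dimensional. Finally, $V_l$ can be chosen so that its boundary avoids any given zero-dimensional set.

Write $\Sigma_l=P^{-1}\partial V_l$. We choose the $V_l$ in turn so that the intersection of any $k\le d+1$ of the $\Sigma_l$ with distinct indices has dimension at most $d-k$; the case $k=d+1$ is the lemma. At step $l$, consider the finitely many non-empty sets $pZ$, where $p\in P$ and $Z$ is either $Q$ or an intersection of earlier sets $\Sigma_{l'}$. By the facts above we can arrange that $\dim(\partial V_l\cap pZ)<\dim Z$ for all of them. Then $\dim(\Sigma_l\cap Z)<\dim Z$, as required.
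\end{proof}

\noindent\textsc{Polycyclic groups.} We write $h(G)$ for the Hirsch length of a virtually polycyclic group $G$. Subgroups and quotients of $G$ are virtually polycyclic of Hirsch length at most $h(G)$, and a subgroup of Hirsch length $h(G)$ has finite index \cite{Seg}. We rely on the following two theorems.

\begin{theorem}[{\cite[Theorem 1.3]{CJMST} and \cite[Theorem 3.5]{DS}}]\label{thm:dad}
Let a virtually polycyclic group $W$ act freely on a compact, metrisable, zero-dimensional space $\Omega$, and let $E\subset W$ be finite. Then there are a finite set $T\subset W$ and an open cover $U_0,\ldots,U_{h(W)}$ of $\Omega$ such that, whenever $e_1,\ldots,e_k\in E$ and the points $\omega,e_1\omega,\ldots,e_k\cdots e_1\omega$ all lie in the same $U_i$, we have $e_k\cdots e_1\in T$.
\end{theorem}

\begin{theorem}[\cite{EW}]\label{thm:ew}
If $H$ is virtually polycyclic and $\sigma$ is a circle-valued $2$-cocycle on $H$ then $\dimnuc C^*(H,\sigma)$ is bounded by a function of $h(H)$ alone.
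\end{theorem}

The next lemma supplies the quantity to which we will apply the pigeonhole principle. The existence of the isolators $I(H)$ in its proof is known \cite{RW}, but we include the short argument.

\begin{lemma}\label{lem:closure}
Let $G$ be virtually polycyclic. There is an integer $m$, and there are assignments to each subgroup $H\le G$ of a number $\kappa(H)\in\{0,\ldots,m\}$ and a subgroup $\overline H\le G$, such that
\begin{enumerate}
\item $H$ has finite index in $\overline H$, and $\overline{gHg^{-1}}=g\overline Hg^{-1}$ for all $g\in G$;
\item if $H\le H'$ then $\overline H\le\overline{H'}$ and $\kappa(H)\le\kappa(H')$;
\item if $H\le H'$ and $\kappa(H)=\kappa(H')$ then $\overline H=\overline{H'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Auslander--Swan theorem \cite{Seg} we may assume that $G\le\mathrm{GL}_k(\Z)$. Let $G_0$ be the kernel of reduction modulo $3$ on $G$. The eigenvalues of an element of $G_0$ generate a torsion-free group \cite[\S17]{Bor}. Hence every cyclic subgroup of $G_0$, and so every subgroup of $G_0$, has connected Zariski closure.

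For $H\le G_0$ let $I(H)$ be the set of elements of $G_0$ having a positive power in $H$. We claim that $I(H)$ is a group in which $H$ has finite index. The Zariski closure $\mathbf H$ of $H$ is connected and soluble, and it contains $I(H)$ because closures of cyclic subgroups are connected. The group $\mathbf V=[\mathbf H,\mathbf H]$ is unipotent, and $[H,H]$ is Zariski dense in it. Thus $[H,H]$ and $G_0\cap\mathbf V$ are both lattices in $\mathbf V(\R)$ \cite[Chapter II]{Rag}, and the first has finite index in the second. In the finitely generated abelian group $(G_0\cap\mathbf H)/(G_0\cap\mathbf V)$, take the elements having a positive power in the image of $H$, and let $J$ be their preimage. Then $J$ is a group containing $I(H)$ in which $H$ has finite index. Hence $J=I(H)$, proving the claim.

For arbitrary $H\le G$ set
\[
\overline H=H\cdot I(H\cap G_0),\qquad \kappa(H)=h(H)+|HG_0/G_0|-1.
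\]
Since $H$ normalises $I(H\cap G_0)$, the set $\overline H$ is a group, and (1) and (2) are clear. In the situation of (3), $H$ has finite index in $H'$, so $I(H\cap G_0)=I(H'\cap G_0)$. Moreover $H'=H(H'\cap G_0)$, and so $\overline{H'}=\overline H$.
\end{proof}

\section{The nuclear dimension of arbitrary crossed products}\label{sec:arb}
Let $G$ act on a compact metrisable space $X$. A \emph{tower} is a triple $(K,S,Y)$, where $K\le G$, the set $S\subset G/K$ is finite, and $Y\subset X$ is a compact $K$-invariant set on which $K$ acts through a finite quotient. Its \emph{levels} are the sets $sY$ with $s\in S$. A \emph{castle} is a finite family of towers $(K_\alpha,S_\alpha,Y_\alpha)$ in which the levels $sY_\alpha$ are disjoint for distinct pairs $(\alpha,s)$. Its \emph{$n$-core} is the union of the levels $sY_\alpha$ for which $B(n)s\subset S_\alpha$.

Levels will often have empty interior, so we cannot hope to cover $X$ by finitely many cores. It will be enough to exhaust it in the following sense.

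\begin{definition}[depth]
The empty set has \emph{$n$-depth at most $M$} for every $M\ge0$. A non-empty compact set $C\subset X$ has \emph{$n$-depth at most $M$} if $M\ge1$ and there is a castle such that every compact subset of $C$ disjoint from its $n$-core has $n$-depth at most $M-1$.
\end{definition}

This property passes to compact subsets and is preserved on increasing $M$. A compact set covered by the $n$-cores of $M$ castles has $n$-depth at most $M$.

\begin{lemma}\label{lem:add}
Let $C\subset X$ be compact and let $\nu:C\to\{0,\ldots,k\}$ be upper semicontinuous. If every compact subset of $C$ on which $\nu$ is constant has $n$-depth at most $M$, then $C$ has $n$-depth at most $(k+1)M$.
\end{lemma}
\begin{proof}
Suppose that $C_1$ has $n$-depth at most $M_1$ and that every compact subset of $C_2\setminus C_1$ has $n$-depth at most $M_2$, where $C_1$ and $C_2$ are compact. We show by induction on $M_1$ that $C_2$ has $n$-depth at most $M_1+M_2$. This is clear if $C_1$ is empty. Otherwise take a castle witnessing the bound for $C_1$. If $C'\subset C_2$ is compact and disjoint from its $n$-core, then the inductive hypothesis applies to $C'\cap C_1$ and $C'$, and gives $C'$ the bound $M_1-1+M_2$.

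The lemma follows on applying this to the closed sets $\{\nu\ge j\}$ for $j=k,k-1,\ldots,0$.
\end{proof}

For the rest of this section $A$, $X$ and $N$ are as in \cref{thm:relative}, except that $G$ is any finitely generated amenable group. We assume that $N'=(\dim X+1)(N+1)$ is finite. The next lemma combines the usual Rokhlin-tower argument \cite{Sza,HW1,HW2} with the treatment of extensions in \cite{WZ}.

\begin{lemma}\label{lem:one}
Let $1\le r\le n$, and let $\cF$ be a finite set of elements $au_g$ with $a\in A$, $\|a\|\le1$ and $g\in B(r)$. Given a castle, there are a function $p:X\to[0,1]$, continuous and equal to $1$ on a neighbourhood of the $n$-core, and an $N'$-coloured factorisation of $A\rtimes G$, such that
\[
\|g\cdot p-p\|\le4r/n\quad(g\in B(r)),\qquad\|\theta\psi(x)-px\|\le4r/n\quad(x\in\cF).
\]
\end{lemma}
\begin{proof}
Let the towers be $(K_\alpha,S_\alpha,Y_\alpha)$, and choose a representative $\tilde s\in G$ for each $s\in G/K_\alpha$. Let $w_\alpha(s)$ be the minimum of $1$ and $1/n$ times the distance from $s$ to the complement of $S_\alpha$ in the Schreier graph of $G/K_\alpha$. Thus $w_\alpha$ vanishes off $S_\alpha$, equals $1$ when $B(n)s\subset S_\alpha$, and satisfies $|w_\alpha(gs)-w_\alpha(s)|\le|g|/n$.

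Choose continuous functions $\varphi_{\alpha,k}:X\to[0,1]$, equal to $1$ near $Y_\alpha$ and supported within distance $1/k$ of $Y_\alpha$, such that $\|g\cdot\varphi_{\alpha,k}-\varphi_{\alpha,k}\|\to0$ for every $g\in K_\alpha$. Such functions are obtained by averaging a function supported very close to $Y_\alpha$ over a F\o lner set of $K_\alpha$. We consider only $k$ so large that the functions $\tilde s\cdot\varphi_{\alpha,k}$ with $s\in S_\alpha$ have pairwise disjoint supports. Set
\[
p_k=\sum_\alpha\sum_{s\in S_\alpha}w_\alpha(s)^2\,\tilde s\cdot\varphi_{\alpha,k}.
\]
This takes values in $[0,1]$ and equals $1$ near the $n$-core.

Let $g\in B(r)$. If $s=gt$ then $g\tilde t\in\tilde sK_\alpha$, and so
\begin{equation}\label{eq:invariance}
\|g\tilde t\cdot\varphi_{\alpha,k}-\tilde s\cdot\varphi_{\alpha,k}\|\to0.
\end{equation}
In $g\cdot p_k$, the terms indexed by $t\in S_\alpha$ with $gt\notin S_\alpha$ have disjoint supports and coefficients at most $r/n$. By \eqref{eq:invariance} the other terms sum to $\sum_\alpha\sum_{s\in S_\alpha}w_\alpha(g^{-1}s)^2\,\tilde s\cdot\varphi_{\alpha,k}+o(1)$. Hence $\|g\cdot p_k-p_k\|\le3r/n+o(1)$.

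Now consider the quotient map
\[
\pi:\cB=\bigoplus_\alpha M_{S_\alpha}(A\rtimes K_\alpha)\longrightarrow B=\bigoplus_\alpha M_{S_\alpha}(A_{Y_\alpha}\rtimes K_\alpha).
\]
By \cref{lem:base} we have $\dimnuc B+1\le N'$. In particular $B$ is nuclear, so $\pi$ has a c.p.c.\ section $\lambda$ by the Choi--Effros theorem \cite{CE}. Let $v_k$ be the row vector over $A\rtimes G$ with entries $u_{\tilde s}\varphi_{\alpha,k}^{1/2}$, for all $\alpha$ and all $s\in S_\alpha$. Disjointness of supports implies that $v_k^*v_k$ is the element $e_k=\bigoplus_\alpha\varphi_{\alpha,k}1_{S_\alpha}$ of $\cB$. The sequence $(e_k)$ is asymptotically central in $\cB$, and for $y\in\ker\pi$ we have $\|v_ky\|=\|e_k^{1/2}y\|\to0$.

Define c.p.c.\ maps $\Phi_k:B\to A\rtimes G$ by $\Phi_k(b)=v_k\lambda(b)v_k^*$. If $bb'=0$ then $\lambda(b)\lambda(b')\in\ker\pi$, and so
\begin{equation}\label{eq:orthogonal}
\Phi_k(b)\Phi_k(b')=v_k\lambda(b)e_k\lambda(b')v_k^*\to0.
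\end{equation}
In the other direction, define $\Psi:A\rtimes G\to\cB$ by letting the $(s,t)$ entry of the $\alpha$-component of $\Psi(x)$ be $w_\alpha(s)w_\alpha(t)\,\mathbb E_{K_\alpha}(u_{\tilde s}^*xu_{\tilde t})$. This map is completely positive. It is contractive because $\Psi(1)$ is diagonal with entries $w_\alpha(s)^2$.

Let $x=au_g\in\cF$. The element $u_{\tilde s}^*xu_{\tilde t}$ is fixed by $\mathbb E_{K_\alpha}$ if $s=gt$, and is annihilated by it otherwise. Using \eqref{eq:invariance}, we obtain
\begin{align*}
v_k\Psi(x)v_k^*&=\sum_\alpha\sum_{\substack{s,t\in S_\alpha\\ s=gt}}w_\alpha(s)w_\alpha(t)\,(\tilde s\cdot\varphi_{\alpha,k})^{1/2}(g\tilde t\cdot\varphi_{\alpha,k})^{1/2}\,x\\
&=\sum_\alpha\sum_{s\in S_\alpha}w_\alpha(s)w_\alpha(g^{-1}s)\,(\tilde s\cdot\varphi_{\alpha,k})\,x+o(1).
\end{align*}
The last sum is within $r/n$ of $p_kx$. Since $\lambda\pi\Psi(x)-\Psi(x)\in\ker\pi$, it follows that
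\[
\|\Phi_k\pi\Psi(x)-p_kx\|\le r/n+o(1).
\]

Finally, choose an $N'$-coloured factorisation $(F,\psi_0,\theta_0)$ of $B$ that approximates $\pi\Psi(\cF)$ to within $r/n$, and put $\psi=\psi_0\pi\Psi$. By \eqref{eq:orthogonal} and \cref{lem:stable} there are maps $\theta_k:F\to A\rtimes G$, c.p.c.\ of order zero on each colour, with $\|\theta_k-\Phi_k\theta_0\|\to0$. Take $p=p_k$ and $\theta=\theta_k$ for $k$ large.
\end{proof}

\begin{proposition}\label{prop:nuclear}
If $X$ has $n$-depth at most $M$ for every $n$ then $\dimnuc(A\rtimes G)+1\le MN'$.
\end{proposition}
\begin{proof}
The elements $au_g$ span a dense subspace, so it suffices to approximate a set $\cF$ as in \cref{lem:one}. Let $n\ge r$ and put $\delta=4r/n$. We define compact sets $C_i$ of $n$-depth at most $M-i$, and continuous functions $q_i:X\to[0,1]$ vanishing off $C_i$, starting from $C_0=X$ and $q_0=1$.

If $C_i$ is non-empty, take a castle witnessing its depth bound. The elements $q_i^{1/2}xq_i^{1/2}$ with $x\in\cF$ are again of the form required by \cref{lem:one}. Applying that lemma to them gives a function $p_i$ and a factorisation $(F_i,\psi_i,\theta_i)$. Set $q_{i+1}=(1-p_i)q_i$, and let $C_{i+1}$ be $C_i$ with the interior of $\{p_i=1\}$ removed.

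After at most $M$ steps $C_i$ is empty and $q_i=0$, so $\sum_ip_iq_i=1$. For $g\in B(r)$ we have $\|g\cdot q_i-q_i\|\le M\delta$, and hence $\|q_i^{1/2}xq_i^{1/2}-q_ix\|\le(M\delta)^{1/2}$ for $x\in\cF$. The maps
\[
\psi(x)=\bigoplus_i\psi_i\big(q_i^{1/2}xq_i^{1/2}\big),\qquad\theta=\sum_i\theta_i
\]
form a factorisation with at most $MN'$ colours, and $\|\theta\psi(x)-x\|\le M\big(\delta+(M\delta)^{1/2}\big)$ for $x\in\cF$. This tends to $0$ as $n\to\infty$.
\end{proof}

\section{Castles for actions of virtually polycyclic groups}\label{sec:poly}
We begin with actions that are free up to a large radius. Let $W$ act on $Q$, and let $E\subset W$ be finite and symmetric with $1\in E$. An \emph{$E$-separated family} is a finite family of pairs $(T_\alpha,Y_\alpha)$, with $T_\alpha\subset W$ finite and $Y_\alpha\subset Q$ compact, such that
\[
ety=t'y'\quad\Longrightarrow\quad\alpha=\beta\text{ and }et=t'
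\]
for all $e\in E$, $t\in T_\alpha$, $t'\in T_\beta$, $y\in Y_\alpha$ and $y'\in Y_\beta$. Its \emph{support} is $\bigcup_\alpha T_\alpha Y_\alpha$.

It is essential in the next lemma that $E'$ does not depend on the action. To achieve this we read \cref{thm:dad}, for a suitable space of colourings, as a local rule. This device is familiar from continuous combinatorics \cite{Ber}.

\begin{lemma}\label{lem:free}
Let $W$ be virtually polycyclic with $h(W)\le h$, let $E$ be as above, and let $d\ge0$. There is a finite set $E'\subset W$ containing $1$ with the following property. Let $W$ act on a compact metrisable space $Q$ with $\dim Q\le d$, and let $D\subset Q$ be a compact set no point of which is fixed by a non-trivial element of $E'$. Then there is an upper semicontinuous function $\nu:D\to\{0,\ldots,d\}$ such that every compact $C\subset D$ on which $\nu$ is constant is covered by the supports of $h+1$ families that are $E$-separated and satisfy $T_\alpha\subset E'$ and $Y_\alpha\subset E'D$.
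\end{lemma}
\begin{proof}
Exhaust $W$ by finite symmetric sets $E_1\subset E_2\subset\cdots$, and put $N_k=|E_k|(d+1)+1$. Let $\Omega$ be the space of sequences $\omega=(\omega_k)_{k\ge1}$ of maps $\omega_k:W\to\{1,\ldots,N_k\}$ such that $\omega_k(ew)\ne\omega_k(w)$ for all $w\in W$ and $e\in E_k\setminus\{1\}$. It is compact, metrisable and zero dimensional, and $W$ acts freely on it by $(v\omega)_k(w)=\omega_k(wv)$. Since $N_k>|E_k|$, any partially defined maps satisfying these inequalities extend greedily to a point of $\Omega$.

Apply \cref{thm:dad} to $\Omega$, and shrink the sets $U_i$ so that they are clopen. Each $U_i$ is the support of an $E$-separated family of clopen sets. Indeed, join two points of $U_i$ if they differ by an element of $E$. The components have uniformly bounded size, so for large $k$ the values $\omega_k(1)$ are distinct on each component. Call the point with the least value the \emph{root} of the component. Then group the roots $\omega$ according to the set $\{t\in W:t\omega\text{ is in the component of }\omega\}$, which is a locally constant function of $\omega$.

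We thus have $h+1$ families $(T_\alpha,\Omega_\alpha)$, possibly empty, that are $E$-separated and whose supports cover $\Omega$. Let $T$ be a finite symmetric set containing $1$ and every $T_\alpha$. There are $k_0$ and a finite set $P_0\ni1$ such that membership of each $\Omega_\alpha$ depends only on the restrictions of $\omega_1,\ldots,\omega_{k_0}$ to $P_0$. Set
\[
P=P_0TETT,\qquad E'=T\cup P^{-1}(E_{k_0}\cup PP^{-1})P.
\]

Now let $Q$ and $D$ be given. No non-trivial element of $E_{k_0}\cup PP^{-1}$ fixes a point of $PD$. By \cref{lem:colour}, for each $k\le k_0$ we may cover $PD$ by compact $E_k$-independent sets $C_{k,1},\ldots,C_{k,N_k}\subset PD$. Let $O_{k,i}$ be an open $E_k$-independent neighbourhood of $C_{k,i}$. Write each $C_{k,i}$ as a finite union of compact pieces, each having a $PP^{-1}$-independent open neighbourhood inside $O_{k,i}$. Apply \cref{lem:position} to all of these pieces and neighbourhoods. This gives open sets $V_l$, each associated with a pair $(k,i)$.

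For $z\in PD$ let $\gamma_k(z)$ be the least $i$ such that $z\in\overline{V_l}$ for some $l$ associated with $(k,i)$. Then $\gamma_k(ez)\ne\gamma_k(z)$ whenever $z,ez\in PD$ and $e\in E_k\setminus\{1\}$. For each $y\in D$ we can therefore choose $\omega^y\in\Omega$ with
\[
\omega^y_k(p)=\gamma_k(py)\qquad(k\le k_0,\ p\in P).
\]
For $w\in TETT$, whether $w\omega^y\in\Omega_\alpha$ is determined by the values $\gamma_k(p_0wy)$ with $p_0\in P_0$ and $k\le k_0$. In particular, it depends only on the point $wy$.

Let $\nu(y)$ be the number of pairs $(p,l)$ with $p\in P$ and $py\in\partial V_l$. This function is upper semicontinuous. Each $l$ contributes at most one pair, since $\overline{V_l}$ is $PP^{-1}$-independent, and so $\nu\le d$. Let $C\subset D$ be a compact set on which $\nu$ is constant. The set of pairs counted by $\nu$ is then locally constant on $C$. Hence so is the set of pairs with $py\in\overline{V_l}$, and hence so are the functions $y\mapsto\gamma_k(py)$. It follows that the sets
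\[
Y_\alpha=\{t^{-1}y:y\in C,\ t\in T_\alpha,\ t^{-1}\omega^y\in\Omega_\alpha\}
\]
are compact. They lie in $E'D$, and the supports of the $h+1$ families $(T_\alpha,Y_\alpha)$ cover $C$.

It remains to check separation. Suppose that $etz=t'z'$, where $e\in E$, $t\in T_\alpha$, $t'\in T_\beta$, $z\in Y_\alpha$ and $z'\in Y_\beta$, with $\alpha$ and $\beta$ in the same family. Write $z=t_0^{-1}y$ as in the definition of $Y_\alpha$. Then $z'=wy$ with $w=t'^{-1}ett_0^{-1}\in TETT$. Whether $w\omega^y\in\Omega_\beta$ depends only on the point $z'$, which lies in $Y_\beta$, so $w\omega^y\in\Omega_\beta$. Since $et(t_0^{-1}\omega^y)=t'(w\omega^y)$, separation in $\Omega$ gives $\alpha=\beta$ and $et=t'$.
\end{proof}

From now on $G$ is virtually polycyclic, $h=h(G)$, and $m$, $\kappa$ and $H\mapsto\overline H$ are as in \cref{lem:closure}. We let $G$ act on a compact metrisable space $X$ with $\dim X\le d$, and write
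\[
H_\rho(x)=\langle G_x\cap B(\rho)\rangle.
\]
Every $x'$ close enough to $x$ satisfies $H_\rho(x')\le H_\rho(x)$. In particular, $x\mapsto\kappa(H_\rho(x))$ is upper semicontinuous.

\begin{proposition}\label{prop:scale}
For all $n,\rho\ge1$ there exists $\rho'\ge\rho$ with the following property. If $C\subset X$ is compact and there is some $j$ such that $\kappa(H_\rho(x))=\kappa(H_{\rho'}(x))=j$ for all $x\in C$, then $C$ has $n$-depth at most $(h+1)(d+1)$.
\end{proposition}
\begin{proof}
We first choose $\rho'$. Only finitely many subgroups $H$ are generated by subsets of $B(\rho)$. Let $b$ bound the indices $[\overline H:H]$ for these subgroups, and let $\cK$ contain one representative of each conjugacy class that occurs among the $\overline H$. For each of the groups $L=\overline H$ fix $g_L\in G$ with $g_L^{-1}Lg_L\in\cK$, and choose $c$ so that all the $g_L$ lie in $B(c)$.

For $K\in\cK$ let $N_K$ be the normaliser of $K$ in $G$, and let $W_K=N_K/K$. Let $K_0$ be the intersection of the subgroups of $K$ of index at most $b$. It is characteristic and of finite index in $K$, and so normal in $N_K$. The fixed set $X_K$ of $K_0$ is therefore $N_K$-invariant, and $W_K$ acts on the compact metrisable space $Q_K=X_K/K$. We have $\dim Q_K\le d$, as in \cref{lem:base}. Write $\pi_K:X_K\to Q_K$ for the quotient map.

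Let $E_K$ be the image of $N_K\cap B(2n+2c)$ in $W_K$, and let $E_K'$ be given by \cref{lem:free}. Since $K/K_0$ is finite, there is $r$ such that, for every $K\in\cK$, every element of $N_K$ whose image lies in $E_K'E_K'$ is congruent modulo $K_0$ to an element of $B(r)$. We set
\[
\rho'=\rho+4n+4r+8c.
\]

Let $C$ be as in the statement. For $x\in C$, part (3) of \cref{lem:closure} allows us to define
\[
L(x)=\overline{H_\rho(x)}=\overline{H_{\rho'}(x)}.
\]
It also shows that $L$ is locally constant on $C$. If $x,gx\in C$ and $\rho+2|g|\le\rho'$ then $gH_\rho(x)g^{-1}\le H_{\rho'}(gx)$, so $gL(x)g^{-1}\le L(gx)$. By symmetry,
\begin{equation}\label{eq:conjugate}
L(gx)=gL(x)g^{-1}\qquad\text{whenever }x,gx\in C\text{ and }|g|\le2n+2r+4c.
\end{equation}

For $x\in C$ write $g_x=g_{L(x)}$, $K(x)=g_x^{-1}L(x)g_x\in\cK$ and $x^*=g_x^{-1}x$. The point $x^*$ is fixed by a subgroup of $K(x)$ of index at most $b$, so $x^*\in X_{K(x)}$. The sets
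\[
D_K=\{\pi_K(x^*):x\in C,\ K(x)=K\}
\]
are compact. Suppose that $w\in E_K'$ fixes $\pi_K(x^*)\in D_K$. Then some $g\in N_K$ with image $w$ fixes $x^*$, and since $K_0$ acts trivially on $X_K$ we may take $g\in B(r)$. Now $g_xgg_x^{-1}\in G_x\cap B(\rho')\subset L(x)$, so $g\in K$ and $w=1$. \cref{lem:free} therefore applies to $D_K$ and gives a function $\nu_K$.

The function $\nu(x)=\nu_{K(x)}(\pi_{K(x)}(x^*))$ is upper semicontinuous on $C$. By \cref{lem:add}, it suffices to cover each compact $C'\subset C$ on which $\nu$ is constant by the $n$-cores of $h+1$ castles.

For each $K$, \cref{lem:free} gives $h+1$ families that are $E_K$-separated and whose supports cover $\{\pi_K(x^*):x\in C',\ K(x)=K\}$. To a member $(T_\alpha,Y_\alpha)$ of one of them we attach the tower
\[
\big(K,\ B(n+c)T_\alpha,\ \pi_K^{-1}(Y_\alpha)\big),
\]
regarding $T_\alpha\subset N_K/K$ as a subset of $G/K$. For $i=0,\ldots,h$, let $\mathcal C_i$ consist of the towers attached to the $i$th families for all $K\in\cK$. If $x\in C'$ and $\pi_K(x^*)\in tY_\alpha$ with $K=K(x)$ and $t\in T_\alpha$, then $x$ lies in the level indexed by $g_xt$, and $B(n)g_xt\subset B(n+c)T_\alpha$. So the $n$-cores cover $C'$, provided that each $\mathcal C_i$ is a castle.

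To see that it is, suppose that two levels $gt\,\pi_K^{-1}(Y_\alpha)$ and $g't'\,\pi_{K'}^{-1}(Y_\beta)$ of $\mathcal C_i$ share a point $z$, where $g,g'\in B(n+c)$, $t\in T_\alpha$ and $t'\in T_\beta$. The point $y=g^{-1}z$ lies in $X_K$, and $\pi_K(y)\in tY_\alpha\subset E_K'E_K'D_K$. Hence $y=ax^*$ for some $a\in N_K\cap B(r)$ and some $x\in C$ with $K(x)=K$. In the same way $y'=g'^{-1}z$ equals $a'x'^*$ for some $a'\in N_{K'}\cap B(r)$ and some $x'\in C$ with $K(x')=K'$. Thus
\[
x'=g_{x'}\,(a'^{-1}g'^{-1}ga)\,g_x^{-1}\,x,
\]
and the group element here has length at most $2n+2r+4c$. By \eqref{eq:conjugate}, the element $a'^{-1}g'^{-1}ga$ conjugates $K$ to $K'$. The definition of $\cK$ then forces $K=K'$, and it follows that $g'^{-1}g\in N_K$.

The image $e$ of $g'^{-1}g$ in $W_K$ lies in $E_K$, and it sends $\pi_K(y)\in tY_\alpha$ to $\pi_K(y')\in t'Y_\beta$. Separation gives $\alpha=\beta$ and $et=t'$, which means that $gt=g't'$ in $G/K$. The two levels therefore have the same index, and the proof is complete.
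\end{proof}

\begin{corollary}\label{cor:depth}
For every $n\ge1$, the space $X$ has $n$-depth at most $(m+1)(h+1)(d+1)$.
\end{corollary}
\begin{proof}
Let $\rho_0=1$, and for $j=0,\ldots,m$ let $\rho_{j+1}=\rho_j'$ be given by \cref{prop:scale}. For $x\in X$ let $\nu(x)$ be the largest $j\in\{0,\ldots,m\}$ such that $\kappa(H_{\rho_j}(x))\ge j$. This is an upper semicontinuous function of $x$. If $\nu(x)=j$ then
\[
j\le\kappa(H_{\rho_j}(x))\le\kappa(H_{\rho_{j+1}}(x))\le j,
\]
where the last inequality holds by maximality of $j$ if $j<m$, and because $\kappa\le m$ if $j=m$. \cref{prop:scale} therefore applies to every compact set on which $\nu$ is constant, and we conclude by \cref{lem:add}.
\end{proof}

\begin{proof}[Proof of \cref{thm:relative}]
We may assume that $\dim X$ and $N$ are finite. \cref{cor:depth} and \cref{prop:nuclear} then give the result with $c(G)=(m+1)(h+1)$.
\end{proof}

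\begin{proof}[Proof of \cref{thm:main}]
The one-point compactification $X^+$ is metrisable and has the same dimension as $X$, and $C_0(X)\rtimes G$ is an ideal of $C(X^+)\rtimes G$. Apply \cref{thm:relative} with $A=C(X^+)$. The algebras in \eqref{eq:N} are the group $C^*$-algebras of subgroups of $G$, so \cref{thm:ew} bounds $N$ in terms of $h(G)$.
\end{proof}

\begin{proof}[Proof of \cref{cor:groups}]
By \cite[Theorem 4.1]{PR}, the algebra $C^*(\Gamma)$ is a twisted crossed product of $C^*(\Lambda)=C(\widehat\Lambda)$ by $\Gamma/\Lambda$. The Pontryagin dual $\widehat\Lambda$ has dimension $\dim_\Q(\Lambda\otimes\Q)$. The algebras in \eqref{eq:N} are twisted group $C^*$-algebras of subgroups of $\Gamma/\Lambda$, so $N$ is finite by \cref{thm:ew}, and \cref{thm:relative} applies.
\end{proof}

\end{document}
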